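\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sP}{\mathsf P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Harmonic measure of the range of tree-indexed random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

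\begin{document}
\maketitle

\begin{abstract}
We study where a random walk coming from infinity first hits a critical branching random walk with $n$ particles in $\Z^d$. For $d=3,4,5$, this hitting distribution is carried by $n^{\delta_d/4+o(1)}$ sites, where $\delta_d$ depends only on $d$. The same constant is the exact dimension of harmonic measure on the support of the integrated super-Brownian excursion, and it is strictly smaller than the dimension of the boundary of this support. For $d\ge6$ there is no such dimension drop. The proofs rest on sharp estimates, differentiability and one exact value for the intersection exponents between Brownian motion and the Brownian snake.
\end{abstract}

\section{Introduction}

Let $(S_k)$ be simple random walk on $\Z^d$, $d\ge3$, with law $\sP_x$ when started at $x$. The \emph{equilibrium measure}, the \emph{capacity} and the \emph{harmonic measure} of a finite set $A\subset\Z^d$ are given, for $x\in A$, by
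\[
e_A(x)=\sP_x(S_k\notin A\text{ for all }k\ge1),\qquad \capa A=\sum_{x\in A}e_A(x),\qquad \omega_A(x)=\frac{e_A(x)}{\capa A}.
\]
The capacity measures how likely a distant walk is to hit $A$. The harmonic measure is the law of the point where it does so.

Let $T_n$ be a Galton--Watson tree with offspring law $\mu$, conditioned to have $n$ vertices. Throughout, $n$ is restricted to values for which this makes sense. Put independent displacements of law $\theta$ on the edges, and let $V_u$ be their sum along the path from the root to $u$. The \emph{range} of this branching random walk is $R_n=\{V_u:u\in T_n\}$, and we write $\omega_n=\omega_{R_n}$. Our assumptions are
\begin{equation}\label{assumption}
\left.
\begin{array}{l}
\mu\text{ has mean }1\text{ and variance }\sigma^2\in(0,\infty),\\
\theta\text{ is symmetric and finitely supported, with covariance }v\,\mathrm{Id},\ v>0.
\end{array}\right\}
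\end{equation}

Bai and Wan \cite{BW} found that $\capa R_n$ has order $n$ for $d\ge7$ and order $n/\log n$ for $d=6$. Below dimension six it has order $n^{(d-2)/4}$ \cite{BH1,BH2}, so that different parts of the range screen one another at every scale. We determine how much of the range stays visible.

\begin{theorem}\label{thm:discrete}
For each $d\ge3$ there is a constant $\delta_d$, depending only on $d$, with the following property. Assume \eqref{assumption} and let $\eps>0$. There is $c>0$ such that, with probability tending to $1$ as $n\to\infty$,
\[
\omega_n\Big(\big\{x\in R_n:\ n^{-\delta_d/4-\eps}\le\omega_n(x)\le n^{-\delta_d/4+\eps}\big\}\Big)\ge1-n^{-c}.
\]
Moreover $\delta_d=4$ for $d\ge6$, while
\begin{equation}\label{drop}
1<\delta_3<\frac{9-\sqrt{17}}2,\qquad 2<\delta_4<4,\qquad 3<\delta_5<4 .
\end{equation}
\end{theorem}

After rescaling by $n^{1/4}$, the set $R_n$ converges to a multiple of the range $\cR$ of the normalized Brownian snake, which is the support of the integrated super-Brownian excursion (ISE).

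\begin{theorem}\label{thm:continuum}
Let $d\in\{3,4,5\}$, and let $\omega$ be the harmonic measure from infinity of the support of ISE. Almost surely,
\[
\lim_{r\to0}\frac{\log\omega(B(x,r))}{\log r}=\delta_d\qquad\text{for $\omega$-almost every }x .
\]
\end{theorem}

The constant $\delta_d$ comes from a family of intersection exponents. Seen from a typical point, $\cR$ looks like a Brownian path, the spine, with a Poisson collection of snakes grafted on it. Keep the part grafted between the first visits of the spine to the spheres of radii $1$ and $L$. Given this set, let $Z(1,L)$ be the largest probability with which a Brownian motion started in the unit ball reaches radius $L$ without hitting it. See Section~\ref{sec:model} for the precise definition.

\begin{theorem}\label{thm:exponents}
Let $d\in\{3,4,5\}$. For every $\lambda>0$ there are $\xi(\lambda),C\in(0,\infty)$ such that
\[
C^{-1}L^{-\xi(\lambda)}\le\E\big[Z(1,L)^\lambda\big]\le CL^{-\xi(\lambda)},\qquad L\ge2 .
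\]
The function $\xi$ is concave and continuously differentiable on $(0,\infty)$, and
\[
\xi(1)=6-d,\qquad \delta_d=d-2+\xi'(1).
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item By Theorem~\ref{thm:discrete}, for any $a\in(0,1)$, the least number of sites carrying harmonic measure $a$ is $n^{\delta_d/4+o(1)}$ in probability. The range itself has $n^{\min(d,4)/4+o(1)}$ sites \cite{LL1,LL2,Zhu}.
\item The upper bounds in \eqref{drop} are the Hausdorff dimensions of $\partial\cR$. For $d=4,5$ this boundary is $\cR$ itself. For $d=3$ its dimension was computed in \cite{MP,HMP}. So a dimension drop occurs exactly below the critical dimension of \cite{BW}.
\item The inequality $\delta_d<d$ is predicted by Bourgain's theorem \cite{Bo}, which applies to every compact set. This accounts for the upper bound in \eqref{drop} when $d=4$, but not when $d=3$ or $5$, and it gives neither the existence of $\delta_d$ nor its universality.
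\item The case $d\ge6$ of Theorem~\ref{thm:discrete} follows at once from a lower bound on the capacity. It is included for comparison.
\item For $d\le5$ the constant $\delta_d$ is implicit. The condition on the covariance in \eqref{assumption} makes the scaling limit isotropic, and we use this repeatedly.
\end{enumerate}
\end{remark}

In the plane, harmonic measure on a continuum has dimension $1$ by Makarov's theorem \cite{Ma}. In higher dimensions there is no universal value, and the dimension may even exceed $d-1$, as Wolff showed \cite{Wo}. General dimension drop theorems, such as that of Azzam \cite{Az}, need Ahlfors regularity and codimension less than one, and do not apply to $\cR$. Among random sets, the closest earlier work is Lawler's study \cite{La2} of the Brownian path in dimensions two and three through intersection exponents. Exponents of this type for the Brownian loop soup are considered in \cite{GLL}. For random walk \emph{on} a Galton--Watson tree, a dimension drop was proved by Lyons, Pemantle and Peres \cite{LPP} in the supercritical case. Curien and Le Gall \cite{CL} proved it, with a universal exponent, in the critical case.

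For branching random walks, the size of the range was studied by Le Gall and Lin \cite{LL1,LL2} and by Zhu \cite{Zhu}. The capacity was studied in \cite{BW} for $d\ge6$. For $d\le5$, Bai and Hu \cite{BH1,BH2} found its order and its scaling limit, answering a question of \cite{BW}. These results concern the total mass of the equilibrium measure. To our knowledge, its distribution over the range has not been determined before.

We follow Lawler's general scheme of submultiplicativity followed by separation. Two features of the snake need new arguments. First, it is not local in scale: for $d\le4$, subtrees grafted arbitrarily far away come back near the marked point. We show that they stop doing so once the law is weighted by the escape probability. Second, we separate scales without any geometric description of the escape routes. We work at the scales where $L^{\xi(\lambda)}\E[Z(1,L)^\lambda]$ reaches a record, and join two configurations by a piece of small capacity. Differentiability then follows because a corner of $\xi$ would produce infinitely many disjoint events of probability bounded below. This is in the spirit of Heurteaux's theorem on quasi-Bernoulli measures \cite{He}. The value $\xi(1)=6-d$ is a low-dimensional counterpart of the identity between escape probabilities and Green's functions used in \cite{La1,BW}. Differentiability at $\lambda=1$ lets us pass to the lattice using upper bounds only.

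Section~\ref{sec:prelim} collects the preliminaries. Theorems~\ref{thm:continuum} and~\ref{thm:exponents} are proved in Section~\ref{sec:snake}, and Theorem~\ref{thm:discrete} in Section~\ref{sec:brw}. Section~\ref{sec:open} states two open problems.

Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $d,\mu,\theta$ and on parameters fixed in the statement being proved. We write $B(x,r)$ for the open Euclidean ball and $B_r=B(0,r)$. Unless stated otherwise, $d\in\{3,4,5\}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Capacity and escape probabilities}

Let $\beta$ be a standard Brownian motion in $\R^d$, with law $\sP_y$ when started at $y$. Let $T_\rho$ be its exit time from $B_\rho$, and let $G(x)=g(|x|)=c_d|x|^{2-d}$ be its Green's function. For a compact set $K$, put
\[
h_K(y)=\sP_y\big(\beta(0,\infty)\cap K=\emptyset\big),\qquad h^\rho_K(y)=\sP_y\big(\beta(0,T_\rho]\cap K=\emptyset\big).
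\]
We use the following classical facts \cite{PS}. The equilibrium measure $e_K$ satisfies $1-h_K=G*e_K$. Its mass is $\capa K$, and $e_K/\capa K$ is the harmonic measure from infinity. The functions $h_K$ and $h_K^\rho$ are subharmonic, in $\R^d$ and $B_\rho$ respectively. They are harmonic off $K$ and vanish on $K$ outside a polar set. In particular, for Lebesgue-almost every $y$ it makes no difference to include time $0$ in their definitions. By subharmonicity,
\begin{equation}\label{mean}
\sup_{|y|\le1}h^\rho_K(y)\le C\int_{B_2}h_K^\rho(y)\,dy,\qquad\rho>2 .
\end{equation}
If $\bar h_K(z,r)$ is the average of $h_K$ over $\partial B(z,r)$, then Newton's theorem gives
\begin{equation}\label{newton}
\bar h_K(z,r)=h_K(z)+\int\big(G(x-z)-g(r)\big)_+\,e_K(dx).
\end{equation}
The word ``polar'' always refers to Brownian motion.

\subsection{The Brownian snake}

Let $\N_x$ be the excursion measure of the Brownian snake from $x$. We write $\zeta_s$ for the lifetime, $\widehat W_s$ for the tip and $\varsigma$ for the duration, normalized by $\N_x(\varsigma>t)=(2\pi t)^{-1/2}$. The range and the occupation measure are
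\[
\cR=\{\widehat W_s:0\le s\le\varsigma\},\qquad\cI=\int_0^\varsigma\delta_{\widehat W_s}\,ds .
\]
Up to a dilation, ISE is $\cI$ under $\N_0(\,\cdot\mid\varsigma=1)$. The following facts are in \cite[Chapters IV--VI]{LG}.

\begin{enumerate}
\item[(S1)] $\N_x(\cR\not\subset B(x,r))=Cr^{-2}$. The tip is H\"older continuous of every order less than $1/4$. Hence, $\N_x$-a.e.\ and for each $\eps>0$, we have $\cI(B(z,r))\ge r^{4+\eps}$ for all $z\in\cR$ once $r$ is small enough.
\item[(S2)] For compact $F$, the function $u_F(x)=\N_x(\cR\cap F\ne\emptyset)$ solves $\Delta u=4u^2$ off $F$. We have $u_{\{y\}}(x)=\frac12|x-y|^{-2}$ if $d=3$, and $u_{\{y\}}=0$ off $y$ if $d\ge4$.
\item[(S3)] For $f\ge0$, $\N_x[\cI(f)]=G*f(x)$ and $\N_x[\cI(f)^2]=4\,G*(G*f)^2(x)$.
\end{enumerate}

The next lemma is the usual second moment bound.

\begin{lemma}\label{lem:thick}
Let $d\in\{4,5\}$ and $s>d-4$. Suppose that a compact set $F\subset\bar B_8$ carries a probability measure $\nu$ with $\nu(B(y,t))\le At^s$ for all $y,t$. Then $u_F(x)\ge c(s,A)>0$ whenever $|x|\le2$ and $\dist(x,F)\ge1/2$.
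\end{lemma}

\begin{proof}
Let $f$ be the convolution of $\nu$ with the uniform density on $B_\eps$, where $\eps<1/8$. Then $G*f(x)\ge c$. The function $G*f$ is bounded near $x$ and is $O(|z|^{2-d})$ at infinity. Also $\int_{B_{20}}(G*f)^2\le C\iint|y-y'|^{-s'}\nu(dy)\nu(dy')\le C$ for $d-4<s'<s$. So the second moment in (S3) is bounded. By Cauchy--Schwarz, $\N_x(\cI(f)>0)\ge c$. Now let $\eps\to0$.
\end{proof}

\subsection{The infinite model}\label{sec:model}

Let $X$ be a Brownian motion started at $0$, called the \emph{spine}. Given $X$, let $\Pi$ be a Poisson process of pairs $(t,W)$ with intensity $4\,dt\,\N_{X_t}(dW)$. For a compact interval $J$, let $K(J)$ be the union of $X(J)$ and the ranges of the atoms with $t\in J$. This is a compact set. Let $\cI(J)$ be the sum of the occupation measures of these atoms. The spine decomposition of the snake \cite[Proposition IV.2 and Lemma V.5]{LG}, read backwards from the marked point, states that for $\Phi\ge0$,
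\begin{multline}\label{palm}
\N_0\Big[\int_0^\varsigma\Phi\big(\zeta_s,-\widehat W_s,\cR-\widehat W_s,\cI-\widehat W_s\big)\,ds\Big]\\
=\int_0^\infty\E\big[\Phi\big(a,X_a,K([0,a]),\cI([0,a])\big)\big]\,da .
\end{multline}
Here $\cI-z$ is the translate of $\cI$ by $-z$. Each side of the spine contributes $2\,dt\,\N_{X_t}$ to the intensity.

For a finite measure $\cI$, put $U_\cI(z)=\int_{B(z,8)}G(x-z)\,\cI(dx)$.

\begin{lemma}\label{lem:potential}
For every finite measure $\cI$, every $A>0$ and every $x\in\R^d$,
\begin{equation}\label{maxprinciple}
\int_{B(x,4)}\one_{\{U_\cI(z)\le A\}}\,G(x-z)\,\cI(dz)\le2^{d-2}A .
\end{equation}
Almost surely, $U_{\cI([0,a])}(0)<\infty$ for all $a$. Moreover, $\N_0$-a.e., the occupation measure charges no polar set, and so $\capa\cR>0$.
\end{lemma}

\begin{proof}
The set $\{U_\cI\le A\}$ is closed. Let $z_*$ be a point of it nearest to $x$. For $z$ in the domain of integration, $|z-z_*|\le2|z-x|<8$. This gives \eqref{maxprinciple}.

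Since $d\le5$, we have $G*(G\one_{B_8})(x)\le C(1+|x|^{-1})$. By (S3), $U_{\cI([0,a])}(0)$ has finite mean. By \eqref{palm}, $\N_0$-a.e.\ we have $U_\cI(z)<\infty$ for $\cI$-a.e.\ $z$. Then \eqref{maxprinciple} shows that $\cI$ is an increasing limit of measures of bounded potential.
\end{proof}

Let $\tau_r$ be the exit time of $X$ from $B_r$. For $0<r<\rho$, define
\[
K[r,\rho]=K([\tau_r,\tau_\rho]),\qquad Z(r,\rho)=\sup_{|y|\le r}h^\rho_{K[r,\rho]}(y),
\]
and set $Z(r,r)=1$. For integers $0\le i\le j$ we abbreviate
\[
K_{i,j}=K[2^i,2^j],\qquad Z_{i,j}=Z(2^i,2^j).
\]
The \emph{block} $(i,j)$ consists of the spine and the atoms during $[\tau_{2^i},\tau_{2^j}]$. Let $\cF_i$ be generated by the spine and the atoms up to time $\tau_{2^i}$. By the strong Markov property of $X$ and isotropy, a rotation invariant function of the block $(i,j)$ is independent of $\cF_i$. By scaling, $Z_{i,j}$ has the law of $Z_{0,j-i}$. The strong Markov property of $\beta$ gives
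\begin{equation}\label{submult}
Z_{0,n}\le Z_{0,i}\,Z_{j,n},\qquad0\le i\le j\le n .
\end{equation}

\section{The Brownian snake in low dimensions}\label{sec:snake}

\subsection{The intersection exponents}

By \eqref{submult} and Fekete's lemma, for $\lambda>0$ the limit
\[
\xi(\lambda)=-\lim_{n\to\infty}\frac1n\log_2\E[Z_{0,n}^\lambda]\in[0,\infty]
\]
exists, and
\begin{equation}\label{fekete}
\E[Z_{0,n}^\lambda]\ge2^{-n\xi(\lambda)}\qquad\text{for all }n.
\end{equation}
The function $\xi$ is nondecreasing, and it is concave by H\"older's inequality.

\begin{lemma}\label{lem:cover}
Let $\lambda,\eta>0$ and $\xi_*<\xi(\lambda)$. Let $\mathcal D_r$ be the family of dyadic cubes of side $r$ at distance at least $2\eta$ from $0$. Then $\N_0$-a.e., for all small dyadic $r$,
\[
\sum_{D\in\mathcal D_r}e_\cR(D)^\lambda\le r^{(d-2)\lambda+\xi_*-4}.
\]
\end{lemma}

\begin{proof}
Fix $\eps>0$ with $\xi_*+4\eps<\xi(\lambda)$, and put $Y(z)=\sup_{\bar B(z,8r)}h_\cR$. If $\dist(z,D)\le r$, then $D\subset B(z,4r)$, and \eqref{newton} gives $e_\cR(D)\le Cr^{d-2}Y(z)$. If $D$ meets $\cR$ and $r$ is small, these points $z$ have $\cI$-measure at least $r^{4+\eps}$, by (S1). Hence, for small $r$,
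\[
\sum_{D\in\mathcal D_r}e_\cR(D)^\lambda\le Cr^{(d-2)\lambda-4-\eps}\int_0^\varsigma\one_{\{|\widehat W_s|\ge\eta\}}Y(\widehat W_s)^\lambda\,ds .
\]
Restrict the integral to $\zeta_s\le A$. By \eqref{palm}, its $\N_0$-integral is then at most $A\,\E[Z(8r,\eta)^\lambda]\le Cr^{\xi_*+3\eps}$. Markov's inequality and the Borel--Cantelli lemma bound the restricted integral by $r^{\xi_*+2\eps}$ for all small dyadic $r$. Since $\sup\zeta<\infty$, the lemma follows.
\end{proof}

The measure $e_\cR$ is nonzero and has no atom at $0$. So Lemma~\ref{lem:cover} with $\lambda=1$ shows that
\begin{equation}\label{xiupper}
\xi(1)\le6-d .
\end{equation}
By monotonicity and Jensen's inequality, $\xi$ is finite everywhere.

The set $K_{0,1}\cap B_{3/2}$ contains the range of some atom, so it is not polar. Hence $Z_{0,1}<1$ almost surely. By \eqref{fekete} with $n=1$,
\begin{equation}\label{unbounded}
\xi(\lambda)>0\ \text{ for all }\lambda>0,\qquad\lim_{\lambda\to\infty}\xi(\lambda)=\infty .
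\end{equation}

For a given $\lambda>0$ we use the notation
\[
\xi=\xi(\lambda),\qquad q_n=\E[Z_{0,n}^\lambda],\qquad s_n=\max_{0\le k\le n}2^{k\xi}q_k,\qquad H_n=-\log_2Z_{0,n}.
\]
Thus $1\le s_n=2^{o(n)}$. Let $\Q_n$ be the probability measure with density $Z_{0,n}^\lambda/q_n$. If $E$ is a rotation invariant event of the block $(i,j)$ and $j\le n$, then \eqref{submult} gives
\begin{equation}\label{window}
\E[Z_{0,n}^\lambda;E]\le q_i\,\PP(E)\,q_{n-j}.
\end{equation}

\subsection{Localization}

We first show that a distant block is unlikely to come near the origin while avoiding a given path.

\begin{lemma}\label{lem:return}
Fix $M\ge2$. There are $c,C>0$ with the following property. Let $\rho=2^j\ge8M$, and let $\gamma$ be the range of a path from a point of $B_2$ to $\partial B_\rho$. If $d=4$, assume that $\gamma$ is polar. Then
\[
\PP\big(K_{j,j+1}\cap\bar B_M\ne\emptyset,\ K_{j,j+1}\cap\gamma=\emptyset\ \big|\ \cF_j\big)\le C\rho^{-c}.
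\]
\end{lemma}

\begin{proof}
Put $w(x)=\N_x(\cR\cap\bar B_M\ne\emptyset,\ \cR\cap\gamma=\emptyset)$. We claim that, for some $c\in(0,1)$,
\begin{equation}\label{wbound}
w(x)\le C|x|^{-2-c},\qquad4M\le|x|\le2\rho .
\end{equation}
Given this, the lemma follows. Indeed, the spine hits $\bar B_{4M}$ during the block with probability at most $C\rho^{2-d}$. If it does not, one of the atoms counted by $w$ must occur. Their expected number is at most
\[
C\int_{B_{2\rho}}G(x-X_{\tau_\rho})\,|x|^{-2-c}\,dx\le C\rho^{-c}.
\]

\emph{The case $d=5$.} The function $u_{\bar B_M}$ is subharmonic off $\bar B_M$ and vanishes at infinity. So $w\le u_{\bar B_M}\le C|x|^{-3}$.

\emph{The case $d=3$.} We use a comparison from \cite{MP}. Let $y$ be the starting point of $\gamma$. Then $w\le\tilde w:=u_{\bar B_M}-u_{\{y\}}$, and by (S2),
\[
\Delta\tilde w=4(u_{\bar B_M}+u_{\{y\}})\,\tilde w\ge4|x-y|^{-2}\,\tilde w .
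\]
The function $|x-y|^{-p}$ with $p=(1+\sqrt{17})/2>2$ solves the corresponding equation. The maximum principle gives $\tilde w\le C|x-y|^{-p}$ for $|x|\ge4M$.

\emph{The case $d=4$.} Let $4M\le|x|\le2\rho$. The path meets every sphere of radius $t\in[|x|/4,|x|/2]$. Push the uniform law of $t$ forward to the first point of the path on that sphere. Lemma~\ref{lem:thick} with $s=1$ and scaling then give $u_\gamma(x)\ge c|x|^{-2}$.

Off $\gamma\cup\bar B_M$ we have $w=u_{\gamma\cup\bar B_M}-u_\gamma$, and therefore $\frac12\Delta w\ge4u_\gamma w$. Also $w\le u_{\bar B_M}\le C|x|^{-2}$ for $|x|\ge4M$. Since $\gamma$ is polar, for a Brownian motion started off $\gamma$ the process $w(\beta_s)\exp(-4\int_0^su_\gamma(\beta_r)\,dr)$ is a bounded submartingale until $\beta$ hits $\bar B_{4M}$. Let $w_*(t)$ be the supremum of $w$ on $\partial B_t\setminus\gamma$, and let $T$ be the hitting time of $\bar B_t$. Optional stopping gives $w\le w_*(t)$ outside $B_t$. For $4M\le t\le\rho$ it also gives
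\[
w_*(2t)\le w_*(t)\ \mathsf E_x\Big[\exp\Big(-\frac c{t^2}\int_0^T\one_{\{|\beta_r|\le2t\}}\,dr\Big);\,T<\infty\Big],\qquad|x|=2t .
\]
The last factor does not depend on $t$, and it is strictly less than $\sP_x(T<\infty)=1/4$. Iterating proves \eqref{wbound}.
\end{proof}

\begin{lemma}\label{lem:local}
Fix $\lambda>0$ and $M\ge2$. There is a sequence $\eps_m\to0$ such that, for all large $m$ and all $n\ge m$,
\[
\E\big[Z_{0,n}^\lambda\,;\ K_{0,n-m}\not\subset B_{2^n/M}\ \text{ or }\ K_{m,n}\cap\bar B_M\ne\emptyset\big]\le\eps_m\,s_n2^{-n\xi}.
\]
\end{lemma}

\begin{proof}
Let $j<n-m$. The block $(j,j+1)$ has mean duration at most $C4^j$. By (S1), $\PP(K_{j,j+1}\not\subset B_{2^n/M})\le C4^{j-n}$. By \eqref{window}, the first event contributes at most
\[
C\sum_{j<n-m}4^{j-n}q_jq_{n-j-1}\le Cs_n2^{-n\xi}\sum_{k>m}4^{-k}s_k .
\]

Now let $m\le j<n$ and $E_j=\{K_{j,j+1}\cap\bar B_M\ne\emptyset\}$. We have $Z_{0,n}\le\widetilde Z\,Z_{j+1,n}$, where
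\[
\widetilde Z=\sup_{|y|\le1}h^{2^j}_{K_{0,j+1}}(y)\le Z_{1,j}.
\]
Apply \eqref{mean}, condition on $\gamma=\beta[0,T_{2^j}]$, and use Lemma~\ref{lem:return}. This is allowed because a Brownian path in $\R^4$ is polar. We obtain
\[
\E[\widetilde Z\,\one_{E_j}\mid\cF_j]\le C2^{-cj}\int_{B_2}h^{2^j}_{K_{0,j}}(y)\,dy\le C2^{-cj}Z_{1,j}.
\]
Use $\widetilde Z\le Z_{1,j}$ if $\lambda\ge1$, and Jensen's inequality if $\lambda<1$. In both cases $\E[\widetilde Z^\lambda;E_j]\le C2^{-cj}q_{j-1}$, with a new constant $c>0$. So the second event contributes at most
\[
C\sum_{m\le j<n}2^{-cj}q_{j-1}q_{n-j-1}\le Cs_n2^{-n\xi}\sum_{j\ge m}2^{-cj}s_j .
\]
Both series converge, since $s_k=2^{o(k)}$.
\end{proof}

\subsection{Gluing and differentiability}

\begin{proposition}\label{prop:glue}
Fix $\lambda>0$ and $p\in(0,1)$. There is $C_*<\infty$ with the following property. Let $n_1,n_2\ge C_*$ and $n=n_1+n_2$. Let $I_1,I_2$ be intervals such that
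\[
\E\big[Z_{0,n_i}^\lambda;\,H_{n_i}\in I_i\big]\ge p\,s_{n_i}2^{-n_i\xi},\qquad i=1,2 .
\]
Then
\[
\E\big[Z_{0,n}^\lambda;\,H_n\in I_1+I_2+[-C_*,C_*]\big]\ge C_*^{-1}s_{n_1}s_{n_2}2^{-n\xi}.
\]
\end{proposition}

\begin{proof}
Let $c_H>0$ be such that $\inf_{\bar B_1}f\ge c_H\sup_{\bar B_1}f$ for every nonnegative harmonic function $f$ on $B_2$. Fix $M\ge2$ with $M^{2-d}\le c_H/2$. Then fix $m$ with $\eps_m\le p/4$ in Lemma~\ref{lem:local}. Put $\rho=2^{n_1}$ and
\begin{gather*}
K^-=K_{0,n_1-m},\qquad K^\circ=K_{n_1-m,n_1+m},\qquad K^+=K_{n_1+m,n},\\
Z^-=Z_{0,n_1-m-2},\qquad Z^+=Z_{n_1+m+1,n},\\
Y^-=\sup_{|y|\le1}h^\rho_{K^-}(y),\qquad Y^+=\sup_{|y|\le\rho}h^{2^n}_{K^+}(y).
\end{gather*}
Then $Z_{0,n_1}\le\min(Y^-,Z^-)$ and $Z_{n_1,n}\le\min(Y^+,Z^+)$.

\emph{Step 1: the inner and outer blocks.} For $A>1$, define
\begin{align*}
E^-&=\big\{K^-\subset B_{\rho/M},\quad Z^-\le AY^-,\quad-\log_2Z^-\in I_1+[-\log_2A,0]\big\},\\
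E^+&=\big\{K^+\cap\bar B_{2\rho}=\emptyset,\quad Z^+\le AY^+,\quad-\log_2Z^+\in I_2+[-\log_2A,0]\big\}.
\end{align*}
The event $E^-$ holds as soon as $H_{n_1}\in I_1$, $K^-\subset B_{\rho/M}$ and $Z^-\le AZ_{0,n_1}$. Moreover,
\[
\E[Z_{0,n_1}^\lambda;\,Z^->AZ_{0,n_1}]\le A^{-\lambda}q_{n_1-m-2}\le A^{-\lambda}2^{(m+2)\xi}s_{n_1}2^{-n_1\xi}.
\]
Fix $A$ with $A^{-\lambda}2^{(m+2)\xi}\le p/4$. The same reasoning applies to the block $(n_1,n)$ after scaling. With Lemma~\ref{lem:local}, we get
\begin{equation}\label{goodblocks}
\E[(Z^-)^\lambda;E^-]\ge\tfrac p2s_{n_1}2^{-n_1\xi},\qquad\E[(Z^+)^\lambda;E^+]\ge\tfrac p2s_{n_2}2^{-n_2\xi}.
\end{equation}

Suppose that $E^-\cap E^+$ holds. By Harnack's inequality, a Brownian motion started on $\partial B_\rho$ avoids both $K^+$ and $B_{\rho/M}$ until $T_{2^n}$ with probability at least $c_HY^+-M^{2-d}Y^+\ge c_HY^+/2$. Therefore
\begin{equation}\label{mainterm}
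\sup_{|y|\le1}h^{2^n}_{K^-\cup K^+}(y)\ge\frac{c_H}2Y^-Y^+\ge\frac{c_H}{2A^2}Z^-Z^+ .
\end{equation}

\emph{Step 2: the middle block.} For $\kappa>0$, let
\[
E^\circ=\big\{K^\circ\subset\{2^{-m-1}\rho\le|x|\le2^{m+1}\rho\},\quad\capa K^\circ\le\kappa\rho^{d-2}\big\}.
\]
Its probability does not depend on $\rho$, and it is positive. Indeed, with positive probability the spine stays in a thin tube around a radial segment and all atoms of the block have small diameter. The capacity of the tube tends to $0$ with its width, because $d\ge3$.

Suppose that $E^\circ$ holds. Consider a path from $\bar B_1$ that avoids $K^-\cup K^+$ until $T_{2^n}$ but hits $K^\circ$ before that time. It first reaches radius $2^{-m-2}\rho$ while avoiding $K_{0,n_1-m-2}$. It then hits $K^\circ$. Finally, starting in $\bar B_{2^{m+1}\rho}$, it reaches radius $2^n$ while avoiding $K_{n_1+m+1,n}$. By the strong Markov property, this has probability at most
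\[
Z^-\cdot g(2^{-m-2}\rho)\,\kappa\rho^{d-2}\cdot Z^+ .
\]
Fix $\kappa$ so that the middle factor is at most $c_H/(4A^2)$. By \eqref{mainterm} and \eqref{submult},
\[
\frac{c_H}{4A^2}Z^-Z^+\le Z_{0,n}\le Z^-Z^+\qquad\text{on }E^-\cap E^\circ\cap E^+ .
\]
On this event, $H_n$ lies within a constant of $I_1+I_2$. The quantities $(Z^-,E^-)$, $E^\circ$ and $(Z^+,E^+)$ are rotation invariant functions of consecutive blocks, so they are independent. We conclude by \eqref{goodblocks}.
\end{proof}

\begin{proposition}\label{prop:sharp}
For every $\lambda>0$, the sequence $(s_n)$ is bounded.
\end{proposition}

\begin{proof}
Let $C_*$ be given by Proposition~\ref{prop:glue} with $p=1/2$, and suppose that $s_n\to\infty$. For large $n$, the maximum defining $s_n$ is attained at some $k\ge C_*$. Thus $2^{k\xi}q_k=s_k=s_n$. Take $n_1=n_2=k$ and $I_1=I_2=\R$. We obtain
\[
s_{2n}\ge2^{2k\xi}q_{2k}\ge s_n^2/C_* .
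\]
Choose a large $n$ with $s_n\ge2C_*$. Then $s_{2^jn}\ge C_*2^{2^j}$ for all $j$, which contradicts $s_n=2^{o(n)}$.
\end{proof}

\begin{proposition}\label{prop:diff}
The function $\xi$ is differentiable at every $\lambda>0$. Under $\Q_n$, the ratio $H_n/n$ converges to $\xi'(\lambda)$ in probability.
\end{proposition}

\begin{proof}
Let $a\le b$ be the right and left derivatives of $\xi$ at $\lambda$, and let $s=\sup_ns_n$. For $h>-\lambda$ we have $\Q_n[2^{-hH_n}]=\E[Z_{0,n}^{\lambda+h}]/q_n$. So, for each $\eps'>0$ and every sufficiently small fixed $h>0$,
\begin{equation}\label{chernoff}
\Q_n\big[2^{h((a-\eps')n-H_n)}\big]\to0,\qquad\Q_n\big[2^{h(H_n-(b+\eps')n)}\big]\to0 .
\end{equation}
It therefore suffices to prove that $a=b$.

Fix $u>0$. Apply \eqref{fekete} at $\lambda\pm u/n$, together with $q_n\le s2^{-n\xi}$ and concavity. For large $n$ this gives
\[
\Q_n\big[2^{u(a-H_n/n)}\big]\ge1/s,\qquad\Q_n\big[2^{u(H_n/n-b)}\big]\ge1/s .
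\]
Let $0<\eps'<\eps$. By \eqref{chernoff}, the event $\{H_n/n<a-\eps'\}$ contributes $o(1)$ to the first expectation. Hence
\[
1/s\le2^{u\eps'}\,\Q_n\big(|H_n/n-a|\le\eps\big)+2^{-u\eps}+o(1).
\]
Let $n\to\infty$, then $\eps'\to0$, then $u\to\infty$. Treating $b$ in the same way, we find
\[
\liminf_{n\to\infty}\Q_n\big(|H_n/n-x|\le\eps\big)\ge1/s,\qquad x\in\{a,b\},\ \eps>0 .
\]

Now apply Proposition~\ref{prop:glue} with $p=1/(2s^2)$ and $n_1=\lfloor tn\rfloor$, where $t\in(0,1)$. Take $I_1=n_1[a-\eps,a+\eps]$ and $I_2=n_2[b-\eps,b+\eps]$. We obtain
\[
\liminf_{n\to\infty}\Q_n\big(|H_n/n-ta-(1-t)b|\le2\eps\big)\ge1/(sC_*).
\]
The constant $C_*$ depends on neither $t$ nor $\eps$. If $a<b$, choose more than $sC_*$ values of $t$, and then $\eps$ so small that the corresponding events are disjoint. This is a contradiction.
\end{proof}

\subsection{The exponent of a single Brownian motion}

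In this subsection and the next, $\lambda=1$.

\begin{proposition}\label{prop:exact}
We have $\xi(1)=6-d$.
\end{proposition}

\begin{proof}
By \eqref{xiupper}, it is enough to show that $q_n\le C2^{-n(6-d)}$. Put $z_0=X_{\tau_1}$. Let $E_n$ be the event that
\begin{gather*}
K_{0,n-m}\subset B_{2^n/9},\qquad K_{m,n}\cap\bar B_9=\emptyset,\\
U_{\cI([\tau_1,\tau_{2^m}])}(z_0)\le A,\qquad\tau_{2^{n-m}}-\tau_{2^{n-m-1}}\ge4^n/A .
\end{gather*}
By Lemma~\ref{lem:local} and Proposition~\ref{prop:sharp}, we can fix $m$ so that the first line has $\Q_n$-probability at least $3/4$. By \eqref{window} and Lemma~\ref{lem:potential}, we can then fix $A$ so that $\Q_n(E_n)\ge1/2$ for all large $n$. Define
\[
\Phi(K,\cI)=\one_{\{U_\cI(0)\le A\}}\,\one_{\{2^{n-m-2}\le\diam K\le2^n\}}\,\sup_{|y|\le2}h_K(y).
\]

A Brownian motion started on $\partial B_{2^n}$ never hits $B_{2^n/9}$ with probability at least $1/2$. So on $E_n$, for every $t\in[\tau_{2^{n-m-1}},\tau_{2^{n-m}}]$,
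\[
\Phi\big(K([\tau_1,t])-z_0,\ \cI([\tau_1,t])-z_0\big)\ge Z_{0,n}/2 .
\]
The model restarted at time $\tau_1$ and translated by $-z_0$ has the original law. Hence \eqref{palm} gives
\begin{equation}\label{palmlower}
\N_0\Big[\int\Phi(\cR-z,\cI-z)\,\cI(dz)\Big]\ge\frac{4^n}{4A}\,q_n .
\end{equation}

On the other hand, $h_\cR(z)=0$ for $\cI$-a.e.\ $z$, by Lemma~\ref{lem:potential}. For such $z$, subharmonicity and \eqref{newton} give
\[
\sup_{\bar B(z,2)}h_\cR\le C\,\bar h_\cR(z,4)\le C\int_{B(z,4)}G(x-z)\,e_\cR(dx).
\]
Integrate over $\{U_\cI\le A\}$ with respect to $\cI$, and apply Fubini's theorem and \eqref{maxprinciple}. The left side of \eqref{palmlower} is then at most
\[
CA\ \N_0\big[\capa\cR\,;\ 2^{n-m-2}\le\diam\cR\le2^n\big]\le C\,2^{n(d-2)}4^{-n},
\]
by (S1). This proves the proposition.
\end{proof}

\subsection{The dimension drop}

Put $\alpha=\xi'(1)$, $\chi_3=(\sqrt{17}-1)/2$ and $\chi_4=\chi_5=0$.

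\begin{proposition}\label{prop:drop}
We have $0<\alpha<6-d-\chi_d$.
\end{proposition}

\begin{proof}
The function $\xi$ is concave and tends to infinity by \eqref{unbounded}, so $\alpha>0$. For the upper bound, we show that a configuration which lets $\beta$ escape has atypically few large atoms.

Let $y$ be uniform in $B_2$ and independent of the model, and start $\beta$ at $y$. Let $E$ be the event that $\beta[0,T_{2^n}]$ misses $K_{0,n}$. Its conditional probability given $y$ and the model is almost surely $Y=h^{2^n}_{K_{0,n}}(y)$. We have $Y\le Z_{1,n}$, and $\E[Y]\ge cq_n$ by \eqref{mean}. By Propositions~\ref{prop:sharp} and~\ref{prop:diff}, for every $\eps>0$,
\begin{equation}\label{Ylarge}
\E\big[Y;\,Y>2^{-(\alpha-\eps)n}\big]=o(q_n).
\end{equation}

\emph{Step 1: counting atoms.} For $3\le j\le n-3$, let $J_j$ be the set of times $t\in[\tau_{2^j},\tau_{2^{j+1}})$ with $t\le\tau_{2^j}+4^j$ and $|X_t|\ge2^{j-1}$. Call an atom \emph{large} if, for some such $j$, it is grafted at a time in $J_j$, and its range leaves $B_{3\cdot2^j}$ and does not contain $y$. Given $(X,y)$, the number $N$ of large atoms is Poisson. By (S1), its mean $\Lambda$ is at most $Cn$.

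Let $\Lambda'$ be the intensity, given $(X,\beta)$, of large atoms which hit $\beta[0,T_{2^n}]$. We claim that
\begin{equation}\label{kappas}
\Lambda'\ge\sum_{j=3}^{n-3}\kappa_j,
\end{equation}
where the $\kappa_j$ are independent and almost surely positive, with a common law that does not depend on $n$. Take $\kappa_j=|J_j|\inf f_j(x)$, where the infimum is over $2^{j-1}\le|x|\le2^{j+1}$ and $f_j$ is defined as follows.

For $d=4,5$, let $f_j=u_{F_j}$ with $F_j=\beta[T_{2^{j+2}},T_{2^{j+3}}]\setminus B_{3\cdot2^j}$. The set $F_j$ has Hausdorff dimension $2$. So $\inf f_j>0$ by Frostman's lemma and Lemma~\ref{lem:thick}. The condition $y\notin\cR$ is automatic, by (S2).

For $d=3$, let $z=\beta_{T_{2^{j+2}}}$ and $D=\bar B_{2^{j-2}}$, and put
\[
f_j(x)=\N_x(z\in\cR,\ \cR\cap D=\emptyset)=u_{D\cup\{z\}}(x)-u_D(x).
\]
This function is nonnegative, blows up at $z$, and solves $\Delta f_j=4(u_{D\cup\{z\}}+u_D)f_j$ on a connected domain. So it is positive, by the strong maximum principle.

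In both cases, scaling, isotropy and the strong Markov property show that the $\kappa_j$ are independent and identically distributed. This proves \eqref{kappas}. Since $\E[e^{-t\kappa_3}]\to0$ as $t\to\infty$, there is $\kappa>0$ such that $\PP(\Lambda'<2\kappa n)\le2^{-4n}=o(q_n)$ for large $n$.

\emph{Step 2: comparison of two laws.} Let $F=\{N\le\Lambda-\kappa n\}$. This event depends only on $y$ and the model. Given $(X,\beta)$ and $E$, the atoms form a Poisson process restricted to those that miss the path. So $N$ is then Poisson with mean $\Lambda-\Lambda'$. By Chebyshev's inequality,
\begin{equation}\label{Fc}
\E[Y;F^c]=\PP(E\cap F^c)\le\PP(\Lambda'<2\kappa n)+\frac{Cn}{(\kappa n)^2}\PP(E)=o(q_n).
\end{equation}
In contrast, given $(X,y)$ and $y\notin K_{0,n}$, the variable $N$ is still Poisson with mean $\Lambda$. Under this conditioning $F$ has probability at most $2^{-c_0n}$, for some $c_0>0$.

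Next, $\PP(y\notin K_{0,n})\le C2^{-n\chi_d}$. This is trivial for $d=4,5$. For $d=3$, by (S2), the probability is at most
\[
\E\Big[\exp\Big(-2\int_{\tau_1}^{\tau_{2^n}}|X_t-y|^{-2}dt\Big)\Big].
\]
Since $\chi_3(\chi_3+1)=4$, the process $|X_t-y|^{\chi_3}\exp(-2\int_{\tau_1}^t|X_r-y|^{-2}dr)$ is a nonnegative local martingale for $t\ge\tau_1$. This gives the bound.

Finally, $Y=0$ almost surely on $\{y\in K_{0,n}\}$. By \eqref{Ylarge} and \eqref{Fc}, for large $n$,
\[
c\,2^{-n(6-d)}\le\E\big[Y;\,F,\ Y\le2^{-(\alpha-\eps)n}\big]\le C\,2^{-n(\alpha-\eps+c_0+\chi_d)}.
\]
As $c_0$ does not depend on $\eps$, we get $\alpha\le6-d-\chi_d-c_0$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:continuum} and \ref{thm:exponents}}

For $d\in\{3,4,5\}$ we define $\delta_d=d-2+\alpha$. Proposition~\ref{prop:drop} gives $d-2<\delta_d<4-\chi_d$, which is \eqref{drop}. Theorem~\ref{thm:exponents} follows from \eqref{fekete}, \eqref{unbounded} and Propositions~\ref{prop:sharp}, \ref{prop:diff} and~\ref{prop:exact}. Here we use that $Z(1,L)$ is monotone in $L$, and that a differentiable concave function is continuously differentiable.

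To prove Theorem~\ref{thm:continuum}, put $\psi(\lambda)=(d-2)\lambda+\xi(\lambda)-4$. Then $\psi(1)=0$ and $\psi'(1)=\delta_d$. Given $\eps>0$, choose $h\in(0,1)$ with
\[
\psi(1+h)>h(\delta_d-\eps),\qquad\psi(1-h)>-h(\delta_d+\eps).
\]
Call a cube $D\in\mathcal D_r$ \emph{heavy} if $e_\cR(D)>r^{\delta_d-\eps}$, and \emph{light} if $e_\cR(D)<r^{\delta_d+\eps}$. By Lemma~\ref{lem:cover}, the total mass of heavy and light cubes is at most
\[
r^{-h(\delta_d-\eps)}\sum_De_\cR(D)^{1+h}+r^{h(\delta_d+\eps)}\sum_De_\cR(D)^{1-h}\le r^c
\]
for some $c>0$ and all small dyadic $r$. A cube of $\mathcal D_r$ adjacent to a heavy cube is either heavy or has smaller mass than it. So these cubes have total mass at most $Cr^c$.

By the Borel--Cantelli lemma, for $e_\cR$-a.e.\ $x$ with $|x|>3\eta$ and all small dyadic $r$, the cube containing $x$ is not light, and neither it nor any adjacent cube is heavy. Thus
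\[
e_\cR(B(x,r))\le3^dr^{\delta_d-\eps},\qquad e_\cR(B(x,3r))\ge r^{\delta_d+\eps}.
\]
Letting $\eps,\eta\to0$ proves the assertion $\N_0$-a.e. By scaling, it holds almost surely under $\N_0(\,\cdot\mid\varsigma=1)$.\qed

\section{The branching random walk}\label{sec:brw}

We assume \eqref{assumption} and write $\ell=n^{1/4}$. Let $T$ be the unconditioned Galton--Watson tree. Recall that $\PP(\#T=n)\ge cn^{-3/2}$ for admissible $n$, and that $\PP(\#T>k)\sim2(2\pi\sigma^2k)^{-1/2}$.

We use the convergence of discrete snakes \cite{JM,Mar}. List the vertices of $T_n$ in lexicographical order and run through them in unit time. Then the pair
\begin{equation}\label{snake}
\Big(\frac{\sigma\,|u|}{2\ell^2},\ \sqrt{\frac{\sigma}{2v}}\ \frac{V_u}{\ell}\Big)
\end{equation}
converges in law, for the uniform topology, to $(\zeta,\widehat W)$ under $\N_0(\,\cdot\mid\varsigma=1)$. Here $|u|$ is the generation of $u$.

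\begin{lemma}\label{lem:cap}
For $d\in\{3,4,5\}$, the variables $\ell^{2-d}\capa R_n$ and their inverses are tight. For $d\ge6$ and $\eps>0$, we have $\PP(\capa R_n\ge n^{1-\eps})\to1$.
\end{lemma}

\begin{proof}
Stronger results are in \cite{BW,BH2}; we give a short argument under \eqref{assumption}. The upper bound follows from \eqref{snake}. Let $\hat G$ be the Green's function of $S$. The variational principle gives
\[
\capa R_n\ge n^2\Big/\sum_{u,u'\in T_n}\hat G(V_u-V_{u'}).
\]
A pair of vertices at distance $k$ contributes at most $C(k+1)^{1-d/2}$ to the sum, in expectation. By \cite{DJ}, the expected number of pairs at distance $k\ge1$ is at most $Cnk$. There are $n^2$ pairs in all. Splitting at $k=\sqrt n$, the sum has mean at most $Cn^2\ell^{2-d}$ if $d\le5$, and at most $Cn\log n$ if $d\ge6$. We conclude by Markov's inequality.
\end{proof}

From now on $d\in\{3,4,5\}$.

\subsection{The discrete infinite model}

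We use the infinite model of \cite{BW}, with the two sides of the spine merged. Let $(\hat X_k)$ be a $\theta$-walk started at $0$. Independently for each $k\ge1$, give $\hat X_k$ a number $j$ of children with probability $(j+1)\mu(j+1)$. This law has mean $\sigma^2$. Each child is displaced according to $\theta$ and starts an independent unconditioned branching random walk, called a \emph{side tree}.

Let $\hat\tau_r$ be the exit time of $\hat X$ from $B_r$. Let $\hat K[r,\rho]$ be the union of the ranges of the side trees grafted at times in $(\hat\tau_r,\hat\tau_\rho]$. Define
\[
\hat Z(r,\rho)=\max_{|y|\le r+1}\sP_y\big(S\text{ avoids }\hat K[r,\rho]\text{ until it has left }B_\rho\big).
\]
Let $\hat q_\lambda(r,\rho)$ be the maximum of $\E[\hat Z(r,\rho)^\lambda\mid\hat X_{\hat\tau_r}=x]$ over the possible values $x$. As in \eqref{submult},
\begin{equation}\label{dsub}
\hat q_\lambda(r,\rho')\le\hat q_\lambda(r,\rho)\,\hat q_\lambda(\rho,\rho'),\qquad r\le\rho\le\rho' .
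\end{equation}

The scaling limit of this model is that of Section~\ref{sec:model}. Divide space by $r$ and spine time by $r^2/v$, and start the spine at $x_r$, where $x_r/r\to x$. The spine converges to a Brownian motion started at $x$, jointly with its exit times from balls. By \eqref{snake}, a side tree with $k\asymp r^4$ vertices is asymptotically a snake of duration $t=4v^2k/(\sigma^2r^4)$. Larger side trees appear at rate
\[
\frac{r^2}v\,\sigma^2\,\PP(\#T>k)\longrightarrow4(2\pi t)^{-1/2}=4\,\N_0(\varsigma>t).
\]
By Poisson approximation we obtain the following.

\begin{enumerate}
\item[(P)] Fix $\eps_1>0$ and $L>1$. The side trees grafted before the spine leaves $B_{Lr}$, and having between $\eps_1r^4$ and $r^4/\eps_1$ vertices, converge in law to the atoms of $\Pi$ with the corresponding times and durations. The convergence is joint with the spine, and the ranges converge in the Hausdorff metric.
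\end{enumerate}

For $u\in T_n$, put
\[
Y_u(r,\rho)=\max_{|y-V_u|\le r+1}\sP_y\big(S\text{ avoids }R_n\text{ until it has left }B(V_u,\rho)\big).
\]

\begin{lemma}\label{lem:many}
For $\lambda>0$, $1\le r<\rho$ and $k_0\ge2$,
\[
\E\Big[\sum_{u\in T_n,\ |u|\ge k_0}Y_u(r,\rho)^\lambda\Big]\le\frac{Cn^{3/2}}{k_0}\Big(\hat q_\lambda(r,\rho)+e^{-ck_0/\rho^2}\Big).
\]
\end{lemma}

\begin{proof}
Sum over the vertices $u$ of generation $k$ in the unconditioned tree, and view the tree from $u$. By the many-to-one formula and the symmetry of $\theta$, we obtain the infinite model up to spine time $k$, with one more independent branching random walk rooted at $0$. In this representation,
\[
Y_u(r,\rho)^\lambda\le\hat Z(r,\rho)^\lambda\one_{\{\hat\tau_\rho\le k/2\}}+\one_{\{\hat\tau_\rho>k/2\}}.
\]
The right side depends only on the model up to time $k/2$. Its mean is at most $\hat q_\lambda(r,\rho)+Ce^{-ck/\rho^2}$.

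Except with probability $Ce^{-ck}$, at least $ck$ side trees are grafted at times in $(k/2,k]$. Their sizes are independent and in the domain of normal attraction of a stable law of index $1/2$. By the local limit theorem, their total size takes any given value with probability at most $Ck^{-2}$. So, given the model up to time $k/2$, the whole tree has $n$ vertices with probability at most $Ck^{-2}$. Divide by $\PP(\#T=n)$ and sum over $k\ge k_0$.
\end{proof}

\subsection{Estimates on escape probabilities}

The next lemma says that a walk which comes close to the range hits it nearby. An estimate of this kind is the main step of \cite{BH2}. We prove the local form that we need.

\begin{lemma}\label{lem:beurling}
Fix $\eta,\rho,\eps>0$. As $n\to\infty$ and then $s\to0$, the following event has probability tending to $1$. For all $x\in R_n$ with $|x|\ge\eta\ell$ and all $y$ with $|y-x|\le s\ell$,
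\[
\sP_y\big(S\text{ hits }R_n\text{ before leaving }B(x,\rho\ell)\big)\ge1-\eps .
\]
\end{lemma}

\begin{proof}
We begin with one block. Almost surely, $K[1,2]$ contains the range of an atom lying in $B_{3/2}$. Use (P), and apply Lemma~\ref{lem:cap} to the side trees given their sizes. We find $\kappa>0$ such that, for large $r$ and uniformly in $\hat X_{\hat\tau_r}$, the set $\hat K[r,2r]\cap B_{3r/2}$ has capacity at least $\kappa r^{d-2}$ with probability at least $1-2^{-13}$. The Green's function of $S$ killed outside $B_{2r}$ is at least $cr^{2-d}$ on $B_{3r/2}\times B_{3r/2}$. So on this event the last exit decomposition gives $\hat Z(r,2r)\le1-c\kappa$. Hence there is $\lambda>0$ with $\hat q_\lambda(r,2r)\le2^{-12}$ for all large $r$. By \eqref{dsub}, for small $s$ and large $n$,
\[
\hat q_\lambda(2s\ell,\sqrt s\,\ell)\le Cs^6 .
\]

By \eqref{snake} and (S1), the following two properties hold with probability as close to $1$ as we wish, provided that $\eta'$ and $s$ are small and $n$ is large:
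\begin{itemize}
\item every vertex with $|V_u|\ge\eta\ell/2$ has $|u|\ge\eta'\ell^2$;
\item for every $x\in R_n$, at least $s^5n$ vertices satisfy $|V_u-x|\le s\ell$.
\end{itemize}
Suppose that they hold and that the event in the lemma fails, with $s$ small. Then at least $s^5n$ vertices have $|u|\ge\eta'\ell^2$ and $Y_u(2s\ell,\sqrt s\,\ell)>\eps$. By Lemma~\ref{lem:many} and Markov's inequality, this has probability at most
\[
\frac{C}{\eps^\lambda\eta's^5}\big(s^6+e^{-c\eta'/s}\big),
\]
which tends to $0$ with $s$.
\end{proof}

\begin{proposition}\label{prop:transfer}
For all $\lambda,\eps>0$ there is $C$ such that $\hat q_\lambda(1,\rho)\le C\rho^{-\xi(\lambda)+\eps}$ for all $\rho\ge1$.
\end{proposition}

\begin{proof}
We show that, for a constant $C_0$ depending only on $d$ and for every $L\ge8$,
\begin{equation}\label{oneblock}
\limsup_{r\to\infty}\hat q_\lambda(r,Lr)\le C_0^\lambda\,\E[Z(2,L/2)^\lambda].
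\end{equation}
By Theorem~\ref{thm:exponents}, the right side is less than $L^{-\xi(\lambda)+\eps}$ when $L$ is large. The proposition then follows by iterating \eqref{dsub}.

To prove \eqref{oneblock}, pass to a subsequence along which the maximizing starting points of the spine, divided by $r$, converge to a point of $\partial B_1$. Let $f_r(y)$ be the probability maximized in $\hat Z(r,Lr)$. It is a nonnegative subharmonic function of $y\in B_{Lr}$. Averaging the bound on exit distributions in \cite[Lemma 6.3.7]{LaLi} over radii gives
\[
\hat Z(r,Lr)\le C_0\,\bar f_r,
\]
where $\bar f_r$ is the average of $f_r$ over $B_{2r}\cap\Z^d$.

Fix $\eps_1,\eta,\eps_2>0$. Keep the side trees that are grafted before the spine leaves $B_{Lr/2}$ and have between $\eps_1r^4$ and $r^4/\eps_1$ vertices. By Skorokhod's theorem, we may assume that the convergence in (P) is almost sure. From the range of each limiting atom, remove the open ball of radius $\eta$ around its root. Let $F$ be the union of the remaining compact sets.

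The number of kept trees is tight, and given their sizes they are independent conditioned branching random walks. Apply Lemma~\ref{lem:beurling} to each of them. We find $s>0$ such that, for large $r$, the following holds outside an event of probability $\eps_2$. If the walk comes within distance $sr$ of $rF$ by the time it leaves $B_{Lr/2}$, then with conditional probability at least $1-\eps_2$ it hits $\hat K[r,Lr]$ before leaving $B_{Lr}$. Therefore, outside that event,
\[
f_r(y)\le\eps_2+\sP_y\big(S\text{ stays at distance at least $sr$ from $rF$ until it has left }B_{Lr/2}\big).
\]
Apply Donsker's theorem and Fatou's lemma, and then let $\eps_2\to0$. This gives
\[
\limsup_{r\to\infty}\E[\bar f_r^{\,\lambda}]\le\E\Big[\Big(\frac1{|B_2|}\int_{B_2}\sP_y\big(\beta[0,T_{L/2}]\cap F=\emptyset\big)\,dy\Big)^\lambda\Big].
\]
Now let $\eta,\eps_1\to0$. Countable sets are polar, so in the limit we may replace $F$ by the union of the ranges of all atoms of $K[1,L/2]$.

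It remains to see that adding the spine does not change the avoidance probability. For $d=4,5$ the spine is polar. For $d=3$, suppose that $\gamma=\beta[0,T_{L/2}]$ contains a point $X_t$ of this part of the spine. Then $u_\gamma(X_{t'})\ge\frac12|X_{t'}-X_t|^{-2}$, by (S2). By L\'evy's modulus of continuity, this is not integrable in $t'$ on either side of $t$. So almost surely some atom hits $\gamma$.

The average over $B_2$ thus converges to that of $h^{L/2}_{K[1,L/2]}$, which is at most $Z(2,L/2)$. This proves \eqref{oneblock}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:discrete}}

First let $d\ge6$. By Lemma~\ref{lem:cap}, with probability tending to $1$, every site has $\omega_n(x)\le1/\capa R_n\le n^{-1+\eps}$. The sites with $\omega_n(x)<n^{-1-\eps}$ have total mass at most $n^{-\eps}$. This proves the theorem with $\delta_d=4$.

Now let $d\in\{3,4,5\}$ and write $e_n=e_{R_n}$. Since $\xi(1)=6-d$ and $\xi'(1)=\alpha$, there are $h\in(0,1)$ and $c_1>0$ with
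\begin{equation}\label{choiceh}
\xi(1+h)-h(\alpha-\eps)\ge6-d+c_1,\qquad\xi(1-h)+h(\alpha+\eps)\ge6-d+c_1 .
\end{equation}
Let $\eta>0$ be small, and put $k_0=\ell^{2-3\eta}$ and $\rho=\ell^{1-2\eta}$.

\emph{Vertices near the root.} The steps are bounded and centered. By Hoeffding's inequality and a union bound, with probability tending to $1$, all vertices with $|u|<k_0$ lie in $B_{\ell^{1-\eta}}$. Their sites then have $e_n$-mass at most
\[
\capa\big(B_{\ell^{1-\eta}}\cap\Z^d\big)\le C\ell^{(d-2)(1-\eta)}.
\]

\emph{The other vertices.} We have $e_n(V_u)\le Y_u(1,\rho)$. By Lemma~\ref{lem:many} and Proposition~\ref{prop:transfer}, for $\lambda=1\pm h$,
\[
\E\Big[\sum_{|u|\ge k_0}e_n(V_u)^\lambda\Big]\le C\ell^{4-\xi(\lambda)+C_1\eta},
\]
where $C_1$ does not depend on $\eta$. Call a site $x$ \emph{atypical} if $e_n(x)\notin[\ell^{-\alpha-\eps},\ell^{-\alpha+\eps}]$. An atypical site satisfies
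\[
e_n(x)\le\ell^{h(\alpha-\eps)}e_n(x)^{1+h}+\ell^{-h(\alpha+\eps)}e_n(x)^{1-h}.
\]
By \eqref{choiceh}, the atypical sites occupied by some vertex with $|u|\ge k_0$ have expected $e_n$-mass at most $C\ell^{d-2-c_1+C_1\eta}$.

Fix $\eta$ with $C_1\eta<c_1/2$. Combining the two bounds, there is $c_2>0$ such that, with probability tending to $1$, all atypical sites together have $e_n$-mass at most $\ell^{d-2-c_2}$. By Lemma~\ref{lem:cap}, $\capa R_n=\ell^{d-2+o(1)}$ in probability. So, with probability tending to $1$, the atypical sites have harmonic measure at most $\ell^{-c_2/2}$, and every other site of $R_n$ satisfies
\[
\ell^{-\delta_d-2\eps}\le\omega_n(x)\le\ell^{-\delta_d+2\eps}.
\]
Since $\ell=n^{1/4}$ and \eqref{drop} has already been proved, this completes the proof.\qed

\section{Open problems}\label{sec:open}

\subsection{The multifractal spectrum}

Proposition~\ref{prop:drop} shows that $\xi$ is not linear. We expect it to be strictly concave, as Lawler proved for the Brownian exponents \cite{La2}. We also expect that the points of $\cR$ where harmonic measure has local dimension $d-2+\xi'(\lambda)$ form a set of Hausdorff dimension $4+\lambda\xi'(\lambda)-\xi(\lambda)$, whenever this number is positive. Lemma~\ref{lem:cover} is the first moment estimate behind this formula. A lower bound would need a two-point estimate, which we have not proved.

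\subsection{The value of the dimension}

Our argument gives no numerical information on $\delta_d$ beyond \eqref{drop}. It would be interesting to decide whether $\delta_3>2$ or $\delta_4>3$. Either inequality would make the support of ISE a natural random example of the phenomenon discovered by Wolff \cite{Wo}. By concavity, $\delta_d\ge2d-8+\xi(2)$, so a good enough estimate for two Brownian motions avoiding the snake would suffice.

\end{document}
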